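# Virasoro and affine symmetries of moduli spaces of sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Virasoro constraints for projective quasi-smooth moduli spaces of sheaves, complexes and pairs. This includes the Pandharipande–Thomas and Donaldson–Thomas theories of every smooth projective threefold, and stable sheaves and parabolic sheaves on every surface. Each constraint is a divergence on the shifted tangent complex, and we show that divergences integrate to zero against the virtual class. We also prove the conjecture of Finkelberg and Kuznetsov that Hecke correspondences give an action of $\widehat{\mathfrak{gl}}_n$ on the cohomology of unobstructed moduli spaces of parabolic sheaves.

## 1. Introduction

Finkelberg and Kuznetsov [FK] proposed that global moduli spaces of parabolic sheaves are governed by an infinite-dimensional Lie algebra, as Hilbert schemes of points are. Two symmetries of this kind have been predicted for moduli of sheaves on general varieties. Their affine symmetry relates spaces with different Chern classes. The later Virasoro symmetry constrains the intersection numbers on each space. We prove both.

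We work over $\mathbb C$, and cohomology has complex coefficients.

### 1.1. The Virasoro constraints

Let $X$ be a smooth connected projective variety. Let $\mathbb D^X$ be the free supercommutative algebra on symbols $p_i(\gamma)$, $i\ge0$, which are linear in $\gamma\in H^*(X)$ and have the parity of $\gamma$. A perfect complex $F$ on $M\times X$ realizes them as descendent classes on $M$:
$$p_i(\gamma)\longmapsto i!\,\pi_*\big(\mathrm{ch}_{i+\dim X-p}(F)\,\gamma\big),\qquad \gamma\in H^{p,q}(X).$$
Here $\pi$ is the projection to $M$. Write $p_i(\gamma)=\int_XP_i\gamma$ with $P_i\in\mathbb D^X\otimes H^*(X)$ even, and let $\sigma$ act on $H^{p,q}(X)$ by $(-1)^p$.

For $k\ge-1$ and $\beta\in H^{0,*}(X)$, define derivations by
$$\mathsf R_k\,p_i(\gamma)=i\,p_{i+k}(\gamma),\qquad \mathsf R_{-1}[\beta]\,p_i(\gamma)=i\,p_{i-1}(\beta\gamma).$$
Put
$$\mathsf T_k=\sum_{i+j=k}\int_X\sigma(P_i)P_j\,\mathrm{td}_X,\qquad \mathsf L_k=\mathsf R_k+\mathsf T_k .$$
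If $r=\operatorname{rk}F\ne0$, also put
$$\mathsf S_kD=-\frac1r\sum_\beta\mathsf R_{-1}[\beta]\big(p_{k+1}(\beta^\vee)D\big).$$
The sum runs over a homogeneous basis of $H^{0,*}(X)$, and the dual basis of $H^{\dim X,*}(X)$ is normalized by $\int_X\beta^\vee\beta=1$.

From now on $M$ is quasi-smooth and *projective*. By this we mean a derived scheme with a closed immersion into a projective space, or a $\mu_N$-gerbe over such a scheme. Put
$$\mathfrak g=\mathbb T_M[-1],\qquad\mathcal G=R\pi_*R\mathcal End(F).$$
The $M$-component of the Atiyah class of $F$ is the Kodaira–Spencer morphism $a:\mathfrak g\to\mathcal G$.

**Theorem A.** Let $D\in\mathbb D^X$.

**(I) Fixed determinant.** If $r\neq0$ and $a$ identifies $\mathfrak g$ with the traceless summand of $\mathcal G$, then
$$\int_{[M]^{\rm vir}}(\mathsf L_k+\mathsf S_k)D=0\qquad(k\ge-1).$$

**(II) Varying determinant.** If $(a,1):\mathfrak g\oplus\mathcal O\to\mathcal G$ is an isomorphism, then
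$$\int_{[M]^{\rm vir}}\ \sum_{k\ge-1}\frac{(-1)^k}{(k+1)!}\,\mathsf L_k\mathsf R_{-1}^{k+1}D=0.$$

**(III) Pairs.** If $M$ is open in the derived stack of morphisms $V\to F$ from a fixed perfect complex $V$ on $X$, then
$$\int_{[M]^{\rm vir}}\big(\mathsf L_k-p_k(\mathrm{ch}(V^\vee)\,\mathrm{td}_X)\big)D=0\qquad(k\ge0).$$

The version for parabolic sheaves is Proposition 6.

**Corollary 1.** The Virasoro constraints hold for:

1. stable pairs, and Hilbert schemes of curves and points, on every smooth projective threefold, in form (I);
2. Gieseker stable torsion-free sheaves of fixed determinant on every smooth projective surface, in form (I);
3. Gieseker stable sheaves of any dimension on any $X$, if $\mathrm{Ext}^{>2}(F,F)=0$ throughout the moduli space, in form (II);
4. Quot schemes of quotients $F=V/K$, if $\mathrm{Ext}^{>1}(K,F)=0$ throughout, in form (III).

In (2) and (3) we assume that there are no strictly semistable sheaves.

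**Previous results.** Oblomkov, Okounkov and Pandharipande predicted the constraints for $\mathbb P^3$ (see [P]). They were formulated for more general threefolds in [MOOP] and [Mo], for surfaces in [vB], and in forms (II) and (III) in [BLM, §1.3]. The main known cases were:

- toric threefolds with stationary insertions [MOOP];
- Hilbert schemes of points on surfaces with $b_1=0$, and the line class on a cubic threefold [Mo];
- curves, and torsion-free sheaves on surfaces with $h^{1,0}=h^{2,0}=0$ [BLM];
- quivers and certain rational surfaces [Bo, LM], K3 surfaces [W], and Quot schemes on curves [R].

Taking $F=I^\bullet[1]$, of rank $-1$, Corollary 1(1) proves [Mo, Conjecture 2] without assuming simple connectivity. (On a threefold, the terms of $\mathsf T_k$ with $\mathrm{td}_0$ and $\mathrm{td}_2$ cancel by symmetry.) As shown there, this implies the vanishing conjecture [Mo, Conjecture 3]. We do not treat Joyce's classes for strictly semistable objects.

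### 1.2. The Finkelberg–Kuznetsov conjecture

Let $C$ be a smooth connected curve of genus $g$ on a smooth projective surface $S$, and let $n\ge2$. A parabolic sheaf is a chain $\cdots\subset E_i\subset E_{i+1}\subset\cdots$ of torsion-free sheaves with $E_{i+n}=E_i(C)$. Equivalently, it is a torsion-free sheaf $E$ on the $n$-th root stack $\mathcal S$ of $(S,C)$. As in [FK], we take $E$ of rank $n$, with each $\mathcal L_i=E_i/E_{i-1}$ of rank one on $C$.

Fix the first Chern classes. Let $\mathcal Y=\bigsqcup_\alpha\mathcal Y_\alpha$ be the moduli space of $\mu$-stable parabolic sheaves, where $\alpha=(-\mathrm{ch}_2E_i)$. Assume it is unobstructed:

**(U)** $\mathrm{Ext}^2(\mathcal E,\mathcal E)_0=0$ for every locally free $\mathcal E\in\mathcal Y$.

By stability and Serre duality, (U) holds if $(K_S+C)\cdot H<0$ for the polarization $H$. On any surface, $\mathcal Y$ may also be replaced by an open subspace that satisfies (U) and contains $E$ exactly when it contains $E^{\vee\vee}$.

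For $\beta\in\mathbb N^{\mathbb Z/n}$, let $\mathfrak E^\beta\subset\mathcal Y_\alpha\times\mathcal Y_{\alpha+\beta}$ consist of the pairs $E\supset E'$ with quotient supported on $C$. Let $\mathfrak K(\beta)$ be the set of isomorphism classes of $\beta$-dimensional nilpotent representations of the cyclic quiver. Their Hall algebra $\mathbf H_n$ has basis $u_\kappa$ and product
$$u_\lambda u_\kappa=\sum_\nu\chi\{M'\subset M_\nu:\ M'\cong M_\lambda,\ M_\nu/M'\cong M_\kappa\}\,u_\nu .$$
Put $\delta=(1,\dots,1)$.

**Theorem B.**

(a) $\mathfrak E^\beta$ has pure dimension $\dim\mathcal Y_\alpha+|\beta|$. Over each connected component of $\mathcal Y_\alpha$, its irreducible components $\mathfrak E_\kappa$ are indexed by $\kappa\in\mathfrak K(\beta)$.

(b) The map $u_\kappa\mapsto[\mathfrak E_\kappa]$ defines an action of $\mathbf H_n$ on $\bigoplus_\alpha H^*(\mathcal Y_\alpha)$.

(c) Let $t$ denote transposition. For $i\in\mathbb Z/n$ and $p>0$, put
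$$e_i=[\mathfrak E^i],\qquad f_i=-e_i^t,\qquad h_i=\deg\mathcal L_{i+1}-\deg\mathcal L_i+2-2g,$$
$$\mathsf a_p=\sum_{\theta\text{ indecomposable},\ \dim\theta=p\delta}[\mathfrak E_\theta],\qquad \mathsf a_{-p}=(-1)^{np}\mathsf a_p^t.$$
These operators define an action of $\widehat{\mathfrak{gl}}_n$ in the following sense. The $e_i,f_i,h_i$ satisfy the relations of $\widehat{\mathfrak{sl}}_n$ at level $C^2+n(2-2g)$. They commute with all $\mathsf a_{\pm p}$, and
$$[\mathsf a_p,\mathsf a_q]=p\,\delta_{p+q,0}\,nC^2 .$$

This carries out the program of [FK, §1.3], where only subsheaves of one fixed bundle were treated. The two levels are independent: the geometric Heisenberg level agrees with the algebraic normalization in [FK, §7] only when $g=1$. Analogous actions were known for framed parabolic sheaves on $\mathbb P^1\times\mathbb P^1$, by torus localization [FFNR, Ne]. For non-parabolic sheaves on general surfaces, see [Ba, MMSV].

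### 1.3. Sources of the method

The proof of Theorem A imitates the loop equations of matrix integrals, with Kapranov's Lie algebra $\mathbb T_M[-1]$ [Ka] in place of the space of matrices. The use of normal deformation to identify a dualizing sheaf is known; see the introduction of [HKR]. The dimension arguments for Theorem B follow Nakajima [Na] and Baranovsky [Ba].

## 2. A divergence theorem for virtual classes

### 2.1. Calculus on a perfect complex

Let $\mathcal N$ and $\mathcal N'$ be perfect complexes on $M$. A *polynomial map* $\mathcal N\to\mathcal N'$ is an element of
$$\bigoplus_pH^*\big(M,\mathrm{Sym}^p(\mathcal N^\vee)\otimes\mathcal N'\big).$$
We call it a *function* if $\mathcal N'=\mathcal O$, and a *vector field* if $\mathcal N'=\mathcal N$. The identity map is a vector field, denoted $x$.

Contraction $v\otimes f\mapsto\partial_vf$ is a morphism
$$\mathrm{div}:\mathcal N\otimes\mathrm{Sym}^{p+1}(\mathcal N^\vee)\to\mathrm{Sym}^p(\mathcal N^\vee).$$
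Equivalently, $\mathrm{div}\,\xi$ is the trace of the derivative of $\xi$. Vector fields act on polynomial maps as derivations. All signs follow the Koszul rule. We use three identities.

**(D1)** For a function $f$, we have $\mathrm{div}(\xi f)=\mathrm{div}(\xi)f+\xi(f)$.

**(D2)** Suppose $\mathcal N=\mathcal N_0\oplus(B\otimes\mathcal O)$, where $B$ is a graded vector space with basis $\{\beta\}$. Write $\xi=\xi_0+\sum\beta f_\beta$ accordingly. Then
$$\mathrm{div}(\xi_0|_{\mathcal N_0})=\Big(\mathrm{div}\,\xi-\sum_\beta\partial_\beta f_\beta\Big)\Big|_{\mathcal N_0}.$$

**(D3)** Suppose $\mathcal N$ has an associative product, and let $\xi=x^{k+1}$. Then
$$\xi(x^i)=i\,x^{i+k},\qquad\mathrm{div}\,\xi=\sum_{i+j=k}\mathrm{Tr}_{\mathcal N}(y\mapsto x^jyx^i).$$

Identities (D1) and (D3) are the Leibniz rule. Identity (D2) says that a trace is the sum of the traces of the diagonal blocks. Their usual proofs use only evaluation, coevaluation and symmetry, so they hold in the homotopy category of perfect complexes.

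For a derived scheme $Z$, put
$$\mathsf H(Z)=\bigoplus_pH^*\big(Z,\mathrm{Sym}^p(\mathbb L_Z[1])\big).$$
This algebra is contravariant in $Z$, and $\mathsf H(M)$ is the algebra of functions on $\mathfrak g$. For $Y$ smooth and projective, we identify $\mathsf H(Y)=\bigoplus H^q(Y,\Omega_Y^p)$ with $H^*(Y)$. We normalize the identification so that $\operatorname{tr}\exp(\mathrm{At})=\mathrm{ch}$.

**Theorem 2.** Let $M$ be projective and quasi-smooth. There are finitely many smooth projective varieties $Y_s$, morphisms $g_s:Y_s\to M$, and classes $\eta_s\in H^*(Y_s)$ such that
$$[M]^{\rm vir}=\sum_sg_{s*}(\eta_s\cap[Y_s]),$$
and such that every vector field $\xi$ on $\mathfrak g$ satisfies
$$\sum_s\int_{Y_s}\eta_s\cdot g_s^*(\mathrm{div}\,\xi)=0.$$

If $M$ is smooth of dimension $d$, this holds because $\Omega_M^{d+1}=0$. The next lemma replaces that vanishing in the virtual case.

### 2.2. Linear algebra

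**Lemma 3.** Let $\ell:N^\vee\to U$ be a map of vector bundles on a derived scheme, with cone $E$, and let $c=\operatorname{rk}N$. There are morphisms
$$w:\mathrm{Sym}^p(E[1])\to\det N[-c]\otimes\mathrm{Sym}^{p+c}(U[1]).$$
They are $\mathrm{Sym}(U[1])$-linear, commute with pullback, and are natural for maps $U\to U'$ under $N^\vee$. If $p=\operatorname{rk}E\ge0$, then $w\circ\mathrm{div}$ is zero on $E^\vee[-1]\otimes\mathrm{Sym}^{p+1}(E[1])$.

*Proof.* A map of vector bundles, or a composable pair of them, is pulled back from a space of matrices modulo general linear groups. It therefore suffices to give equivariant formulas over a classical base.

In bases, $\mathrm{Sym}(E[1])$ is freely generated by odd variables $u_a$, a basis of $U$, and even variables $y_1,\dots,y_c$, a basis of $N^\vee$. Its differential is
$$\mathsf d=\sum_j\ell_j\partial_{y_j},\qquad\ell_j=\sum_a\ell_{ja}u_a .$$
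Put
$$\lambda=\ell_1\cdots\ell_c,\qquad\lambda_j=(-1)^{j-1}\ell_1\cdots\widehat{\ell_j}\cdots\ell_c,\qquad \bar f=f|_{y=0}.$$
Then $\ell_i\lambda_j=\delta_{ij}\lambda$ and $\partial_{u_a}\lambda=\sum_j\ell_{ja}\lambda_j$.

Define $w(f)=\lambda\bar f$. This is a chain map because $\lambda\ell_j=0$, and it has the stated linearity and naturality. Define a homotopy by
$$h(\partial_{y_j}\otimes f)=(-1)^{c-1}\lambda_j\bar f,\qquad h(\partial_{u_a}\otimes f)=0.$$
Both $w$ and $h$ are equivariant once the factor $\det N$ is included. Since $[\mathsf d,\partial_{y_j}]=0$ and $[\mathsf d,\partial_{u_a}]=\sum_j\ell_{ja}\partial_{y_j}$, we get
$$h\mathsf d(\partial_{y_j}\otimes f)=\lambda\,\overline{\partial_{y_j}f},\qquad h\mathsf d(\partial_{u_a}\otimes f)=(-1)^{c-1}(\partial_{u_a}\lambda)\bar f.$$

Let $f$ have polynomial degree $\operatorname{rk}E+1$. Then $\lambda\bar f$ has degree $\operatorname{rk}U+1$ in the odd variables, so it is zero. Differentiating gives
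$$(-1)^{c-1}(\partial_{u_a}\lambda)\bar f=\lambda\,\partial_{u_a}\bar f.$$
Hence $w\circ\mathrm{div}=h\mathsf d$. The target has zero differential, so $h$ is a null-homotopy. ∎

### 2.3. Gysin maps

Let $i:Z\to W$ be a quasi-smooth closed immersion with normal bundle $N$ of rank $c$. A *trace* on $i$ is a morphism $i_*\det N[-c]\to\mathcal O_W$. Traces pull back under derived base change.

If $W$ is smooth, then $\mathbb L_Z$ is the cone of $N^\vee\to i^*\Omega_W$. Composing $w$ with a trace gives a map
$$i_!:\mathsf H(Z)\to\mathsf H(W).$$
Lemma 3 gives the following properties.

- **(G1)** $i_!i^*f=(i_!1)f$.
- **(G2)** $i_!$ commutes with derived base change along any morphism $W'\to W$ of smooth varieties.
- **(G3)** $i_!(\mathrm{div}\,\xi)=0$ if $\xi$ is a vector field on $\mathbb T_Z[-1]$ of polynomial degree $\operatorname{vdim}Z+1$.

The zero section $i:Z\to\mathbb P(N\oplus\mathcal O)$ of a vector bundle is the derived zero locus of a section of the tautological quotient bundle $\mathcal Q$. It carries the *Koszul trace*
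$$i_*\det N[-c]\simeq[\mathcal O\to\mathcal Q\to\dots\to\Lambda^c\mathcal Q]\longrightarrow\mathcal O.$$
If $Z$ is a smooth projective variety, then $i_!1$ is Grothendieck's fundamental class of the zero section in Hodge cohomology. Thus:

- **(G4)** In this case $i_!1=\varkappa\,c_{\rm top}(\mathcal Q)$, where $\varkappa\ne0$ depends only on $c$ and our conventions.

### 2.4. Proof of Theorem 2

First let $M$ be a derived scheme, of virtual dimension $d$. Choose a closed immersion $i:M\to\mathbb P$ into a projective space of dimension larger than $\dim M_{\rm cl}$. It is quasi-smooth. Let $N$ be its normal bundle and $c$ its rank.

**Step 1: a trace on the deformation to the normal bundle.** Let $W$ be the derived blow-up of $\mathbb P\times\mathbb P^1$ along $M\times\{0\}$. We use the following facts from [KR, §4.1].

- There is a quasi-smooth closed immersion $j:M\times\mathbb P^1\to W$, equal to $i\times\mathrm{id}$ away from $0$.
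- The exceptional divisor is $\mathbb P(N\oplus\mathcal O)$, and the base change of $j$ to it is the zero section.
- Locally on $\mathbb P$, the whole construction is a derived base change of the classical construction for $\{0\}\subset\mathbb A^c$.

By adjunction, traces on $j$ are elements of $H^0(M\times\mathbb P^1,\mathcal K)$, where
$$\mathcal K=j^!\mathcal O_W\otimes(\det N_j)^{-1}[c].$$
The formation of $\mathcal K$ commutes with base change, because $j_*j^!\mathcal O_W$ is the dual of the perfect complex $j_*\mathcal O$. In the classical local model, $\mathcal K$ is trivial by the fundamental local isomorphism.

So $\mathcal K$ is trivial on $M'\times\mathbb P^1$ for $M'$ in an open cover of $M$. It is therefore the pullback of the line bundle $R\mathrm{pr}_{M*}\mathcal K$, and restriction of its sections to $M\times\{0\}$ is bijective. Hence the Koszul trace of the zero section extends to a trace on $j$. Fix this trace.

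**Step 2: the varieties $Y_s$.** The classical blow-up $W_0$ of $\mathbb P\times\mathbb P^1$ along $M_{\rm cl}\times\{0\}$ maps to $W$. Its fibre over $0$ is the sum of Cartier divisors
$$\mathbb P(\mathfrak c\oplus1)+\mathrm{Bl}_{M_{\rm cl}}\mathbb P,$$
where $\mathfrak c\subset N|_{M_{\rm cl}}$ is the normal cone. The first divisor maps into $\mathbb P(N\oplus\mathcal O)$. The second is disjoint from the image of $j$.

Choose a projective resolution $\widetilde W\to W_0$ that is an isomorphism away from $0$ and whose fibre over $0$ has smooth components. Write the pullback of $\mathbb P(\mathfrak c\oplus1)$ as $\sum m_sY_s$. Let $g_s$ be the composite $Y_s\to\mathbb P(N\oplus\mathcal O)\to M$, and put $\eta_s=m_s\,c_{\rm top}(\mathcal Q)|_{Y_s}$. By the definition of the virtual class and [Fu, Proposition 3.3],
$$[M]^{\rm vir}=0_N^![\mathfrak c]=\mathrm{pr}_*\big(c_{\rm top}(\mathcal Q)\cap[\mathbb P(\mathfrak c\oplus1)]\big)=\sum_sg_{s*}(\eta_s\cap[Y_s]).$$

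**Step 3: the two fibres.** Let $f\in\mathsf H(M)$. Base change $j$ to $\widetilde W$, and let $\Phi\in H^*(\widetilde W)$ be the Gysin image of the pullback of $f$. We compute its restrictions by (G2).

On the fibre $\mathbb P$ over $\infty$, the class $\Phi$ equals $i_!f$ for some trace on $i$. On components lying over $\mathrm{Bl}_{M_{\rm cl}}\mathbb P$ it vanishes, because the base change of $j$ is empty there.

Over $Y_s$, the base change $j_s:Z_s\to Y_s$ is a pullback of the zero section, with its Koszul trace. The bundle projection retracts the zero section, so the map $Z_s\to M$ is $g_s\circ j_s$. By (G1),
$$\Phi|_{Y_s}=(j_{s!}1)\,g_s^*f .$$
Apply (G2) and (G4) to the section $Y_s\to\mathbb P(g_s^*N\oplus\mathcal O)$. This gives $j_{s!}1=\varkappa\,c_{\rm top}(\mathcal Q)|_{Y_s}$.

The fibres over $0$ and $\infty$ are homologous, so
$$\int_{\mathbb P}i_!f=\varkappa\sum_s\int_{Y_s}\eta_s\,g_s^*f .$$
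By Hodge type, only the part of $f$ of polynomial degree $d$ contributes. For $f=\mathrm{div}\,\xi$, the left side therefore vanishes by (G3).

**Step 4: gerbes.** A $\mu_N$-gerbe has the same functions and vector fields as its base. Its pullback to $Y_s$ has a finite cover by a scheme. We may thus replace $Y_s$ by a smooth projective generically finite cover that lifts to the gerbe, and divide $\eta_s$ by the degree. ∎

## 3. Proof of Theorem A

### 3.1. Descendents and traces

Let $Y$ be smooth and projective, and let $F$ be perfect on $Y\times X$. Write $\mathrm{At}(F)=a_F+b_F$ according to the splitting $\Omega_Y\oplus\Omega_X$.

The two summands commute. Indeed, the Atiyah class in the $X$-direction is natural for the morphism $a_F:F\to F\otimes\Omega_Y[1]$, and it vanishes on the pullback of $\Omega_Y$. Taking the part of $\operatorname{tr}\exp(a_F+b_F)$ of holomorphic degree $i$ on $Y$, we find that $P_i$ is realized by
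$$P_i(F)=\operatorname{tr}\big(a_F^i\,e^{b_F}\big).\tag{1}$$

**Lemma 4.** For perfect complexes $G,F$ on $Y\times X$,
$$\mathrm{Tr}\big(y\mapsto a_F^j\,y\,a_G^i\ \big|\ R\pi_*R\mathcal Hom(G,F)\big)=\int_X\sigma(P_i(G))\,P_j(F)\,\mathrm{td}_X .$$

*Proof.* On $Y\times Y$, consider $\mathcal H=R\pi_*R\mathcal Hom(G_1,F_2)$, where the subscripts indicate the factor of $Y\times Y$. The Atiyah class in the base direction commutes with $R\pi_*$, by base change and the projection formula. By the Leibniz rule,
$$\mathrm{At}(\mathcal H)(y)=a_{F_2}y-y\,a_{G_1}.$$
Left and right composition commute. So the part of $\mathrm{ch}(\mathcal H)$ with holomorphic degrees $i$ and $j$ on the two factors is
$$\frac{(-1)^i}{i!\,j!}\,\mathrm{Tr}\big(y\mapsto a_{F_2}^j\,y\,a_{G_1}^i\big).$$

Grothendieck–Riemann–Roch gives $\mathrm{ch}(\mathcal H)=\int_X\mathrm{ch}(G_1^\vee)\,\mathrm{ch}(F_2)\,\mathrm{td}_X$. The same part of this expression is
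$$\frac{(-1)^i}{i!\,j!}\int_X\sigma(P_i(G_1))\,P_j(F_2)\,\mathrm{td}_X.$$
Now restrict to the diagonal. ∎

### 3.2. The constraints are divergences

Return to $F$ on $M\times X$, and let $b$ be the $X$-component of its Atiyah class. The formula $y\mapsto\operatorname{tr}(ye^b)$ defines a morphism $\mathcal G\to\mathcal O_M\otimes\mathsf H(X)$. It is linear over the central subalgebra $B=H^*(X,\mathcal O_X)$.

The assignment $P_i\mapsto\operatorname{tr}(x^ie^b)$ defines a homomorphism $D\mapsto\widehat D$ from $\mathbb D^X$ to functions on $\mathcal G$. Put $\xi_k=x^{k+1}$. By (D3) and $B$-linearity,
$$\xi_k(\widehat D)=\widehat{\mathsf R_kD},\qquad\partial_\beta\widehat D=\widehat{\mathsf R_{-1}[\beta]D}\quad(\beta\in B).\tag{2}$$

For a function $f$ on $\mathcal G$, restrict along $a$ and put
$$\langle f\rangle=\sum_s\int_{Y_s}\eta_s\,g_s^*(f|_{\mathfrak g}),$$
with the data of Theorem 2.

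**Lemma 5.** We have
$$\langle\widehat D\rangle=\int_{[M]^{\rm vir}}D,\qquad\langle\mathrm{div}(\xi_k\widehat D)\rangle=\int_{[M]^{\rm vir}}\mathsf L_kD,$$
where the divergence is taken on $\mathcal G$.

*Proof.* Restrict to $\mathfrak g$ and pull back to $Y_s$. By functoriality of the Atiyah class, this turns $x$ into the class $a_F$ of the pulled-back family. The first formula follows from (1). By (D3) and Lemma 4, the function $\mathrm{div}\,\xi_k$ turns into the realization of $\mathsf T_k$. The second formula then follows from (D1) and (2). ∎

In cases (I) and (II) we have $\mathcal G=\mathfrak g\oplus(B'\otimes\mathcal O)$, with $B'=B$ and $B'=\mathbb C$ respectively. Write the projection onto the second summand as $y\mapsto\sum_\beta\beta\,\tau_\beta(y)$.

Apply (D2) to $\xi_k\widehat D$, and apply Theorem 2 to the resulting vector field on $\mathfrak g$. Together with Lemma 5, this gives
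$$\int_{[M]^{\rm vir}}\mathsf L_kD=\sum_\beta\big\langle\partial_\beta\big(\tau_\beta(x^{k+1})\,\widehat D\big)\big\rangle.\tag{3}$$

**Case (I).** The projection is $\frac1r\operatorname{tr}$, and $\operatorname{tr}(x^{k+1})$ is the $H^{0,*}(X)$-component of $\operatorname{tr}(x^{k+1}e^b)$. Hence
$$\tau_\beta(x^{k+1})=\tfrac1r\,\widehat{p_{k+1}(\beta^\vee)}.$$
By (2), the right side of (3) is $-\int_{[M]^{\rm vir}}\mathsf S_kD$. This proves (I).

**Case (II).** The only basis element is $\beta=1$. Write $t_k=\tau_1(x^k)$ and $D_k=\mathsf R_{-1}^kD$. Only finitely many $D_k$ are nonzero. Formula (3) becomes
$$\int_{[M]^{\rm vir}}\mathsf L_kD_{k+1}=(k+1)\langle t_k\widehat D_{k+1}\rangle+\langle t_{k+1}\widehat D_{k+2}\rangle,$$
where the first term on the right is absent for $k=-1$. Multiply by $(-1)^k/(k+1)!$ and sum over $k\ge-1$. The right side telescopes to zero. This proves (II).

**Case (III).** Complete $V\to F$ to a cofibre sequence $V\to F\xrightarrow{q}Q$. The shifted tangent complex of a moduli stack of objects is the endomorphism complex, functorially [TV]. So $\mathfrak g$ consists of the endomorphisms of this sequence that are trivialized on $V$. Thus
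$$\mathfrak g=R\pi_*R\mathcal Hom(Q,F),$$
where $y$ acts on $F$ by $yq$ and on $Q$ by $qy$. In particular, the $M$-components of the Atiyah classes of $F$ and $Q$ are $xq$ and $qx$.

Give $\mathfrak g$ the associative product $(y,y')\mapsto yqy'$, and put $\xi_k=(xq)^kx$ for $k\ge0$. Lift $P_i$ to $\operatorname{tr}((xq)^ie^b)$. By (D3), the field $\xi_k$ acts on these lifts as $\mathsf R_k$, and
$$\mathrm{div}\,\xi_k=\sum_{i+j=k}\mathrm{Tr}_{\mathfrak g}\big(y\mapsto(xq)^jy\,(qx)^i\big).$$
We have $P_i(Q)=P_i(F)-\delta_{i0}\,\mathrm{ch}(V)$. By Lemma 4, the pullback of $\mathrm{div}\,\xi_k$ to $Y_s$ therefore realizes $\mathsf T_k-p_k(\mathrm{ch}(V^\vee)\mathrm{td}_X)$. Now apply (D1) and Theorem 2 to $\xi_k\widehat D$. ∎

### 3.3. Proof of Corollary 1

The derived stack of perfect complexes has tangent complex $\mathcal G[1]$. The differential of a classifying map is the Atiyah class, and the differential of the determinant is the trace [STV].

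In cases (1) and (2), take the corresponding open substack of the derived stack of complexes with fixed determinant. For stable pairs, see [PT, §2] and [STV, §5]. The traceless Ext groups vanish outside degrees 1 and 2. So this stack is quasi-smooth and satisfies hypothesis (I). It is a scheme in case (1), and a $\mu_r$-gerbe over a scheme in case (2).

In case (3), choose $l$ with $N=\chi(F(l))>0$, and take the derived stack of stable sheaves with a trivialization of $\det R\Gamma(F(l))$. It is a $\mu_N$-gerbe over the derived moduli scheme. Here $\mathfrak g$ is the fibre of a map $\mathcal G\to\mathcal O$ sending $1$ to $N$, so hypothesis (II) holds.

In case (4), take the derived Quot scheme.

It remains to check projectivity. In each case, the Grothendieck embedding or the GIT construction [HL, LP] gives an ample line bundle on the classical moduli scheme that is a product of powers of the bundles $\det R\pi_*F(l)$. Such a bundle extends to the derived moduli space, after passing to a power in the gerbe case.

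The structure sheaf of a quasi-compact quasi-smooth derived scheme has finitely many nonzero homotopy sheaves, all coherent. By Serre vanishing, the sections of a high power of the ample bundle lift to the derived scheme. They define a closed immersion into projective space. ∎

### 3.4. Parabolic sheaves

A perfect complex $E$ on $M\times\mathcal S$, of any rank, gives complexes $E_n$ on $M\times S$ and $\mathcal L_1,\dots,\mathcal L_n$ on $M\times C$. These realize the algebra $\mathbb D^S\otimes(\mathbb D^C)^{\otimes n}$.

Let $\mathsf R_k$ and $\mathsf R_{-1}[\beta]$ act on all the factors, using $\beta|_C$ on $\mathbb D^C$. Write $\mathsf T_k^X(G,F)=\sum_{i+j=k}\int_X\sigma(P_i(G))P_j(F)\,\mathrm{td}_X$, and put
$$\mathsf T_k=\mathsf T_k^S(E_n,E_n)-\sum_{1\le i<j\le n}\mathsf T_k^C(\mathcal L_i,\mathcal L_j).$$
Let $\mathcal G=R\pi_*R\mathcal End_{\mathcal S}(E)$. Define the trace on $\mathcal G$, and the classes $p_{k+1}(\beta^\vee)$ in $\mathsf S_k$, using $E_n$.

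**Proposition 6.** With these definitions, parts (I) and (II) of Theorem A hold for $E$.

*Proof.* The functors $E\mapsto E_n$ and $E\mapsto\mathcal L_i$ are linear over the base. They induce algebra maps out of $\mathcal G$ that preserve the base component of the Atiyah class. We can therefore define $\widehat D$ as before, and (2) holds.

For families over a smooth projective base, we have in its $K$-theory
$$R\mathrm{Hom}_{\mathcal S}(E,E')=R\mathrm{Hom}_S(E_n,E'_n)-\sum_{1\le i<j\le n}R\mathrm{Hom}_C(\mathcal L_i,\mathcal L'_j).\tag{4}$$
For locally free sheaves, (4) expresses that a parabolic map is a map $E_n\to E_n'$ preserving the flags on $C$. The general case follows by locally free resolutions.

Insert (4) before applying Riemann–Roch in Lemma 4. This identifies $\mathrm{div}\,\xi_k$ with $\mathsf T_k$ on each $Y_s$. The rest of §3.2 is unchanged. ∎

As in §3.3, the proposition applies to moduli spaces of stable sheaves on $\mathcal S$ without strictly semistable points, since these are GIT quotients of Quot schemes [Ni]. Condition (U) is not needed here.

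## 4. Proof of Theorem B

### 4.1. Dimensions and smoothness

A finite-length sheaf $T$ on $\mathcal S$ has class $\beta=(\operatorname{length}T_i)$. A point off $C$ has class $\delta$.

The hull $\mathcal E=E^{\vee\vee}$ of $E\in\mathcal Y$ is stable and locally free. Its fibres over $C$ are regular representations of $\mu_n$. Hence $\chi(E,T)=\chi(T,E)=|\beta|$, while $\chi(T,T)=0$.

For $E'\subset E$ of finite colength, any map $E'\to E\otimes K_{\mathcal S}$ extends to the hulls. Condition (U) therefore gives
$$\mathrm{Hom}(E',E\otimes K_{\mathcal S})=H^0(K_{\mathcal S}).\tag{5}$$
In particular $\mathrm{Ext}^2(E,E)_0=0$. So $\mathcal Y$ is smooth by the Mukai–Artamkin argument [HL, §4.5], and
$$\dim\mathcal Y_{\alpha+\beta}=\dim\mathcal Y_\alpha+2|\beta|.$$

The space of inclusions $E\supset E'$ of class $\beta$ maps injectively to $\mathcal Y\times\mathcal Y$, because hulls are simple. It is proper over the first factor, being a relative Quot scheme. It is also proper over the second: over a discrete valuation ring with fraction field $K$, the limit of $E_K\supset E'_K$ is $E_K\cap(E')^{\vee\vee}$. So its cycles and their transposes act on cohomology. We compose them by convolution in Borel–Moore homology.

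For a correspondence in $\mathcal Y_\alpha\times\mathcal Y_{\alpha'}$, put $m=\frac12(\dim\mathcal Y_\alpha+\dim\mathcal Y_{\alpha'})$.

**Lemma 7.**

(i) Let $\Sigma=C$ or $S$. Consider triples $(E,E',x)$, with $x\in\Sigma$, where $E$ and $E'$ have the same hull and agree away from $x$. The locus where exactly $s$ of the two sheaves fail to be locally free at $x$ has dimension at most $m+\dim\Sigma-s$.

(ii) The locus in $\mathfrak E^\beta$ where $E$ is not locally free has dimension less than $m$. Taking $\beta=0$, locally free sheaves are dense in $\mathcal Y$.

*Proof.* Fix $\mathcal E$ and $x$. The subsheaves of $\mathcal E$ whose quotient has class $\eta\ne0$ and support $x$ form a family of dimension at most $|\eta|-1$. This is [FK, Theorem 1] for $x\in C$, and [Ba, Theorem 2.2] for $x\notin C$.

Stratify the pairs $(E,E')$ by the local classes $\eta_x,\eta_x'$ of $\mathcal E/E$ and $\mathcal E/E'$. We have
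$$m=\dim_{\mathcal E}\mathcal Y+\sum_x(|\eta_x|+|\eta'_x|).$$
Compare the dimension of a stratum with $m$, one point at a time.

- A point moving in $\Sigma$, where exactly $s$ of the sheaves are singular, contributes at most $\dim\Sigma-s$ to the difference.
- A point where $E=E'\ne\mathcal E$ contributes at most $-|\eta_x|$ on $C$, and at most $1-|\eta_x|\le1-n$ off $C$. Both numbers are negative.

This proves (i). In (ii), each point where $E\ne E'$ lies on $C$ and has $s\ge1$, with $s=2$ if $E$ is singular there. ∎

Let $\mathcal T_\beta$ be the stack of finite-length sheaves of class $\beta$.

**Lemma 8.** The stack of surjections $E\to T$, with $E\in\mathcal Y_\alpha$, is smooth over $\mathcal T_\beta$. Consequently, a reduced substack of $\mathcal T_\beta$ of pure dimension $\epsilon$ defines a reduced space of inclusions of pure dimension $m+\epsilon$.

*Proof.* Since $E$ has local projective dimension at most one, $R\mathrm{Hom}(E,T)$ is locally a complex of bundles $K^0\to K^1$, of rank $|\beta|$. Our stack is open in the zero locus of the induced section of $K^1$ on the total space of $K^0$. That total space is smooth over $\mathcal T_\beta$.

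The derivative of the section relative to $\mathcal T_\beta$ is surjective exactly when $\mathrm{Ext}^1(E,E)\to\mathrm{Ext}^1(E,T)$ is surjective. Let $E'$ be the kernel of $E\to T$. By (5) and Serre duality, $\mathrm{Ext}^2(E,E')\to\mathrm{Ext}^2(E,E)$ is an isomorphism. The long exact sequence now gives the required surjectivity. After rigidifying scalars, the dimension is $\dim\mathcal Y_\alpha+|\beta|+\epsilon$. ∎

### 4.2. Proof of (a)

Near a point of $C$, choose coordinates $(z,w)$ with $C=\{w=0\}$, and put $w=y^n$. A finite-length sheaf is then a $\mathbb Z/n$-graded vector space with commuting operators $y$ and $z$, of degrees 1 and 0. It is supported on $C$ when $y$ is nilpotent.

Stratify the sheaves supported on $C$ by the isomorphism class $\kappa$ of the quiver representation $(\Gamma(T),y)$. Locally, the stratum of $\kappa$ is $[\mathrm{End}(M_\kappa)/\mathrm{Aut}(M_\kappa)]$. It is smooth of dimension zero.

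Call $T$ *regular* if its representation at each point of its support is indecomposable. The generalized eigenspaces of a general endomorphism of $M_\kappa$ are indecomposable, so regular sheaves are dense in each stratum. They form an irreducible family, fibred over a configuration space of $C$. Thus the closures $\mathcal T_\kappa$ of the strata are the irreducible components, and all have dimension zero.

Let $\mathfrak E_\kappa$ be the space of inclusions with $E/E'\in\mathcal T_\kappa$. By Lemma 8 it has pure dimension $m$. By Lemma 7(ii), its part with $E$ locally free is dense. Up to scalars, that part is open in a vector bundle over the product of $\mathcal T_\kappa$ with the locally free locus of $\mathcal Y_\alpha$. It is nonempty over every such $E$, since a regular sheaf has a single homogeneous generator at each point. This proves (a).

### 4.3. Proof of (b)

The convolution $[\mathfrak E_\lambda]\circ[\mathfrak E_\kappa]$ is a top-dimensional class on the appropriate $\mathfrak E^\beta$. We compute its coefficient along $\mathfrak E_\nu$ at a point $E\supset E''$ where $T=E/E''$ is regular.

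Intermediate sheaves correspond to subsheaves $T'\subset T$ of type $\lambda$ with quotient of type $\kappa$. Indecomposable representations are uniserial. So there are finitely many such $T'$, and both $T'$ and $T/T'$ are regular.

These $T'$ correspond to the submodules of $M_\nu$ of the same type and cotype that are fixed by the torus scaling its indecomposable summands. Their number is therefore the Euler characteristic in the Hall product. It remains to show that each counts with multiplicity one.

A nilpotent representation close to an indecomposable one is isomorphic to it. Hence regular sheaves are smooth points of their components. By Lemma 8, it suffices to show that the stack of exact sequences with ends in $\mathcal T_\lambda$ and $\mathcal T_\kappa$ is étale over $\mathcal T_\nu$ at $T'\subset T$.

Work at one point of the support, over an Artin local ring. Let $M'\subset M$ be a deformation in which $M'$ and $M/M'$ are constant as quiver representations, of total ranks $l'$ and $l''$. Then $y^{l'+l''}=0$ on $M$. By Nakayama's lemma, a lift $v$ of the generator gives a basis $v,yv,\dots,y^{l'+l''-1}v$. So $M$ is constant too.

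Moreover $M'\supset y^{l''}M$, and equality holds by rank. Conversely, $y^{l''}M$ is stable under any $z$ commuting with $y$. This proves étaleness. The intersections are thus transverse, and (b) follows.

The algebra $\mathbf H_n$ is the enveloping algebra of the positive part of $\mathfrak{gl}_n[t^{\pm1}]$, with the indecomposables as matrix units (see [Sc] and [FK, §§6–7]). In particular, the $e_i$ satisfy the Serre relations. For $p>0$, the element $\mathsf a_p$ corresponds to $\mathrm{Id}\cdot t^p$ and is central in $\mathbf H_n$.

Transposition gives the corresponding relations for $f_i$ and $\mathsf a_{-p}$. The operator $e_j$ lowers $\deg\mathcal L_j$ by one and raises $\deg\mathcal L_{j+1}$ by one, which gives the commutators with $h_i$. Only the mixed commutators remain.

### 4.4. Mixed commutators

Let $\mathcal P_p\subset\mathcal T_{p\delta}\times S$ be the reduced closure of the pairs $(T,x)$ with $\operatorname{supp}T=\{x\}$ and $x\notin C$. It has pure dimension one, by [Ba, Theorem 2.2] applied in rank at least $p$. By Lemma 8 it defines a cycle $Z_p$ of dimension $m+1$ in $\mathcal Y\times\mathcal Y\times S$.

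*Intersecting $Z_p$ with the divisor $x\in C$ gives $\mathsf a_p$.* By (a), the intersection is a combination of the $\mathfrak E_\theta$ with $\theta$ indecomposable of dimension $p\delta$. Near a regular sheaf of type $\theta$, a smooth chart of $\mathcal T_{p\delta}$ is
$$T=\mathbb C[y]/(\phi(y^n)),\qquad z=\psi(y^n),$$
where $\phi$ is monic of degree $p$ and $\deg\psi<p$. In this chart, $\mathcal P_p$ is the smooth locus $\phi=(w-w_0)^p$, and the divisor is $w_0=0$. So every multiplicity is one.

Let $U$ and $V$ each be one of the cycles $\mathfrak E^i$ or $Z_p$, marked by its support point. Let $\epsilon$ be the number of them that are of the second kind. The commutator $[U^t,V]$ is a class of dimension $m+\epsilon$ on the union of the images of two fibre products in $\mathcal Y\times\mathcal Y\times S\times S$.

Where the two marked points differ, these fibre products are isomorphic. Indeed, $E\supset E'\subset E''$ corresponds to $E\subset\widetilde E\supset E''$ by
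$$\widetilde E=E+E'',\qquad E'=E\cap E''.$$
Both are the space of surjections $\widetilde E\to T\oplus T'$, with $T$ and $T'$ of the prescribed kinds and with disjoint supports. By Lemma 8, this space is reduced of the expected dimension, and $U$ and $V$ are smooth at the images of its general points.

So the two convolutions agree there. By excision, $[U^t,V]$ comes from the locus described in Lemma 7(i). There are four cases.

- **$[e_i^t,e_j]$ with $i\ne j$.** The local classes differ by $j-i$, so $s=2$. The support has dimension at most $m-1$, and the commutator vanishes.
- **$[e_i^t,Z_p]$.** Here $x\in C$ and $s\ge1$. The support has dimension at most $m$, and the commutator vanishes.
- **$[e_i^t,e_i]$.** Here $s=0$ or $2$. After pushing forward to $\mathcal Y\times\mathcal Y$, the commutator is a locally constant multiple of the diagonal.
- **$[Z_p^t,Z_q]$.** Only $s=0$ allows dimension $m+2$. The commutator vanishes for $p\ne q$. For $p=q$ it is a locally constant multiple of $\Delta_{\mathcal Y}\times\Delta_S$.

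We compute the two remaining coefficients at a locally free $E$. Only $U^tV$ contributes there, since $E$ has no larger torsion-free modification of finite colength.

**The coefficient of $[e_i^t,e_i]$.** Over the locally free locus, $\mathfrak E^i=\mathcal Y_\alpha\times C$, and it maps injectively to $\mathcal Y_{\alpha+i}$. Its fibre over $E'$ is the scheme of length-one subsheaves of $\mathcal L'_{i+1}$. This has tangent space $\mathrm{Hom}(\mathcal O_x,\mathcal L_{i+1})=0$. So $\mathfrak E^i$ embeds there as a smooth divisor, and the coefficient is the degree of its normal bundle on $\{E\}\times C$.

For the family $E'$ over this curve, put $\Theta=\Delta_*\mathcal L_i$ on $C\times C$. In $K$-theory,
$$\mathcal L'_i=\mathcal L_i-\Theta,\qquad\mathcal L'_{i+1}=\mathcal L_{i+1}+\Theta .$$
Use (4) with the indices shifted to end at $i+1$. The sheaf $E'_{i+1}$ is constant, and so is the class $\mathcal L'_i+\mathcal L'_{i+1}$. Up to trivial bundles, therefore,
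$$T\mathcal Y_{\alpha+i}|_C=R\mathrm{Hom}_C(\mathcal L_i-\Theta,\ \mathcal L_{i+1}+\Theta)=\mathcal L_i^{-1}\mathcal L_{i+1}T_C+T_C .$$
Subtracting $T_C$, we find that the normal bundle has degree $h_i$. Thus $[e_i,f_i]=[e_i^t,e_i]=h_i$.

**The coefficient of $[Z_p^t,Z_p]$.** Take $x\notin C$, and let $\mathrm Q$ be the reduced Quot scheme of length-$p$ quotients of $E$ supported at $x$. The coefficient is the degree of $Z_p^t[\mathrm Q]$.

Off $C$, the space $Z_p$ is, up to scalars, open in the stack of extensions of $T\in\mathcal P_p$ by $E'\in\mathcal Y$. That stack is the total space of the two-term complex $R\mathrm{Hom}(T,E')[1]$, of rank $-np$. Since $Z_p$ is reduced of the expected dimension, $[Z_p]$ is the virtual pullback [KV, §3] of $[\mathcal P_p\times\mathcal Y]$.

Refined Gysin maps commute, so $Z_p^t[\mathrm Q]$ is computed by the virtual pullback of $[\mathcal P_p\times\mathrm Q]$. This depends only on the universal subsheaf over $\mathrm Q$ in a neighbourhood of $x$. The coefficient therefore depends only on $n$ and $p$.

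The same description applies to ordinary rank-$n$ sheaves on $\mathbb P^2$. For these, [Ba, Theorem 4.1] gives the value $(-1)^{np-1}np$. Intersecting with $C\times C$, we obtain
$$[\mathsf a_p^t,\mathsf a_p]=(-1)^{np-1}np\,C^2,\qquad\text{so}\qquad[\mathsf a_p,\mathsf a_{-p}]=np\,C^2.$$

Finally, $\mathcal L_{i+n}=\mathcal L_i\otimes\mathcal O_C(C)$ gives $\sum_ih_i=C^2+n(2-2g)$. The remaining relations follow by transposition. ∎
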